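\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\calL}{\mathcal L}
\newcommand{\calF}{\mathcal F}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\dett}{{\textstyle\det_2}}

\title{Classical solutions of the Monge-Amp\`ere equation between convex domains of Wiener space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove an infinite dimensional version of Caffarelli's regularity theorem. If two probability measures have log-concave densities on open convex subsets of an abstract Wiener space $W$, then the optimal transport map for the Cameron-Martin cost is a diffeomorphism of the first set onto the second. It is locally bi-Lipschitz for the norm of $W$ itself, and it satisfies the Monge-Amp\`ere equation at every point. No smoothness is required of the sets or of the densities. The same method shows that the Brenier map between any two log-concave densities on $\R^d$ is a diffeomorphism between the interiors of their supports, which confirms a conjecture of Klartag and Kolesnikov.
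\end{abstract}

\section{Introduction}

The problem of Monge asks for the cheapest map which carries a probability measure $\rho$ to another one $\nu$. On $\R^d$, for the quadratic cost and absolutely continuous measures, Brenier \cite{Bre} showed that the answer is the gradient of a convex function $\Phi$. Formally, $\Phi$ solves the Monge-Amp\`ere equation
$$
\frac{d\nu}{dx}(\nabla\Phi)\,\det\nabla^2\Phi=\frac{d\rho}{dx}\,,
$$
but the construction defines $\nabla\Phi$ only almost everywhere. The passage to a classical solution is due to Caffarelli \cite{Caf1}: if the measures live on bounded convex domains, with H\"older densities bounded away from zero and infinity, then $\nabla\Phi$ is a diffeomorphism between these domains. Unbounded domains and locally doubling measures are treated in \cite{CF,FJ}. This theory rests on the volumes of the sections of $\Phi$ and on doubling properties, and neither is available in infinite dimension.

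On an abstract Wiener space $(W,H,\mu)$, with the cost $|x-y|_H^2$, Feyel and \"Ust\"unel \cite{FU1} constructed the optimal map $T=I_W+\nabla\varphi$. For $\rho=L_0\cdot\mu$ and $\nu=L_1\cdot\mu$ the equation becomes
\begin{equation}\label{MA}
L_1\circ T\;\dett(I_H+\nabla^2\varphi)\exp\Big\{-\calL\varphi-\frac12|\nabla\varphi|_H^2\Big\}=L_0\,,
\end{equation}
where $\dett$ is the Carleman-Fredholm determinant and $\calL$ is the Ornstein-Uhlenbeck operator. In \cite{FU2} they proved, for $L_0=1$ and $H$-log-concave $L_1$, that $\varphi$ has two Sobolev derivatives and that (\ref{MA}) holds almost surely. Other classes of densities were studied by Bogachev and Kolesnikov \cite{BK1,BK2}, Fang and Nolot \cite{FN}, and \c{C}a\u{g}lar and Demirel \cite{CD}. These results concern equivalence classes of random variables. The dimension free Lipschitz bounds, from Caffarelli's contraction theorem \cite{Caf2} to the recent ones of Gw\'o\'zd\'z \cite{Gw1,Gw2}, control only the directions of the null set $H$, and they require a source of full support. Whether $T$ is continuous on $W$ does not follow from any of these works. Most functionals of stochastic analysis, beginning with L\'evy's area, have no continuous version.

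Our main result, Theorem \ref{main}, is that Caffarelli's conclusion holds in the topology of $W$. Suppose that $L_0$ and $L_1$ are log-concave, positive and continuous on open convex sets $\Om_0$ and $\Om_1$, and zero outside. Then $T$ is a locally bi-Lipschitz, continuously G\^ateaux differentiable bijection of $\Om_0$ onto $\Om_1$. Every term of (\ref{MA}) is continuous on $\Om_0$, and the equation holds with no exceptional set. This applies, for instance, to the laws of a Brownian motion conditioned to stay in two different tubes. To our knowledge even the continuity of $T$ is new, already when $L_0=1$. Our hypothesis is stronger than $H$-log-concavity, and an example in Section \ref{s-main} shows that the conclusion is false for general $H$-log-concave densities.

The argument also gives something new in finite dimension. Klartag and Kolesnikov \cite[Section 1]{KK} work under the hypothesis that the Brenier potential between two log-concave measures is $C^2$ inside the support, and they conjecture that this is always the case. A log-concave density may vanish to infinite order at the boundary, so it need not be locally doubling. Without log-concavity such vanishing does produce singularities, cf.\ the appendix of \cite{CF}. We prove the conjecture in Section \ref{s-finite}.

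The proofs use, in place of sections, the diffusion generated by the linearized Monge-Amp\`ere operator. Kolesnikov \cite{Kol} discovered that this operator has nonnegative Bakry-\'Emery curvature when both measures are log-concave; see also \cite{Kla,KK}. In Section \ref{s-first} we compare the diffusion with an Ornstein-Uhlenbeck process confined to a small ball by a F\"ollmer drift \cite{Fol}, and this bounds $\nabla\varphi$ in $W^*$. The comparison is made through the indefinite form $\la x-x',y-y'\ra$, whose role in transport is explained in \cite{KMW}. In Section \ref{s-interior} we show that interior points go to interior points, by a probabilistic substitute for Caffarelli's argument on extreme points. Section \ref{s-second} estimates the second derivatives, using Bernstein's method and Widman's hole filling \cite{Wid} with heat kernels instead of balls. The local constants come from a compactness argument and are not explicit.

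\section{Preliminaries and notations}

Let $W$ be a separable Banach space and $\mu$ a centered Gaussian measure on $W$ with full support and Cameron-Martin space $H$. The injections $W^*\subset H\subset W$ are dense and compact. We denote the three norms by $\|\cdot\|_*$, $|\cdot|$ and $\|\cdot\|$, and we scale the last one so that $\|e\|\le|e|\le\|e\|_*$. The bracket $\la\cdot,\cdot\ra$ stands for the duality of $W^*$ and $W$ and for the scalar product of $H$. We write $B(x,r)$ for a closed ball of $W$, $\|\cdot\|_2$ for the Hilbert-Schmidt norm and $T\rho$ for the image of $\rho$ under $T$.

Let $Z$ be the Ornstein-Uhlenbeck process $dZ=-Z\,dt+\sqrt2\,dB$ started at $x$, where $B$ is a $W$-valued Brownian motion and $B_1$ has law $\mu$. For a function $\varphi$ which is continuous near $x$ we put, as in the potential theory of Gross \cite{Gro},
\begin{equation}\label{Ldef}
\calL\varphi(x)=\lim_{t\to0}\frac{\varphi(x)-E[\varphi(Z_{t\wedge\tau})]}{t}\,,
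\end{equation}
where $\tau$ is the exit time from a sufficiently small ball around $x$. For a smooth cylindrical function this is $\la\nabla\varphi(x),x\ra-\tr\nabla^2\varphi(x)$.

\begin{definition}
A probability density $L$ with respect to $\mu$ is called admissible if $L=e^{-f}1_\Om$, where $\Om\subset W$ is open and convex and $f:\Om\to\R$ is convex and continuous.
\end{definition}

The boundary of such a set $\Om$ is negligible for $\mu$ and for all its translates. Indeed, it is covered by countably many sets $\{x\in\partial\Om:x+h\in\Om\}$ with $h\in H$, and each of them meets any line parallel to $h$ at most once. Hence every log-concave density which is bounded away from zero on some ball is admissible, up to a null set.

We fix two admissible densities $L_i=e^{-f_i}1_{\Om_i}$, $i=0,1$, and put $\rho=L_0\cdot\mu$, $\nu=L_1\cdot\mu$. Let $d_H$ be the Wasserstein distance for the cost $|x-y|^2$, which is infinite if $x-y\notin H$. We use two results of \cite{FU1}. If $\rho\ll\mu$ and $d_H(\rho,\nu)<\infty$, then the optimal coupling is unique and is given by a map. Moreover, Talagrand's inequality $d_H^2(\sigma,\mu)\le2\,{\rm Ent}(\sigma|\mu)$ holds for every probability $\sigma$.

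\subsection{Cylindrical approximations}\label{s-approx}

Let $e^{-f}1_\Om$ be admissible. Choose continuous affine functions which support $f$ at a dense sequence of points of $\Om$, and let $l_1$ be the first one. Write $W\setminus\overline\Om$ as a countable union of open half-spaces $\{k_i>0\}$, and add all the functions $l_1+mk_i$, $m\ge1$, to the collection. Enumerate it as $l_1,l_2,\dots$ and put
$$
f^j=\frac1j\log\Big(\frac1j\sum_{m\le j}e^{jl_m}\Big)+c_j\,,
$$
where $c_j\ge0$ makes $e^{-f^j}$ a probability density. These functions are convex and cylindrical, with bounded derivatives of every positive order. By dominated convergence $c_j\to0$, and we have
\begin{equation}\label{approx}
\begin{gathered}
f^j\ge-C(1+\|\cdot\|)\ \text{ on }W,\qquad f^j\le f+c_j\ \text{ and }\ f^j\to f\ \text{ on }\Om,\\
f^j\to\infty\ \text{ uniformly near each point of }W\setminus\overline\Om.
\end{gathered}
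\end{equation}
By convexity, $\|\nabla f^j\|_*$ is bounded near each point of $\Om$, uniformly in $j$.

Let $\rho_j=e^{-f_0^j}\cdot\mu$ and $\nu_j=e^{-f_1^j}\cdot\mu$. \emph{Until the end of Section \ref{s-second} we work with this pair and usually omit the index $j$. The positive constants $C$ and $c$ never depend on $j$.}

The functions $f_0,f_1$ depend only on $\pi x$, where $\pi:W\to F$ extends the orthogonal projection onto a finite dimensional space $F\subset W^*$. We are free to enlarge $F$. On $F$ put $U=\frac12|\cdot|^2+f_0$ and $V=\frac12|\cdot|^2+f_1$, and let $\nabla\Phi$ be the Brenier map from $\pi\rho_j$ to $\pi\nu_j$. It is a smooth diffeomorphism \cite{Caf1,CF}. By the contraction theorem \cite{Caf2}, the matrix $g=\nabla^2\Phi$ lies between two positive multiples of the identity, which depend on $j$. Put
$$
\varphi=\Phi-\tfrac12|\cdot|^2,\qquad\psi=\Phi^*-\tfrac12|\cdot|^2,\qquad\xi=\nabla\varphi,
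$$
where $\Phi^*$ is the Legendre transform, and extend these functions to $W$ through $\pi$. Then $T=I_W+\xi$ is the optimal map from $\rho_j$ to $\nu_j$, with inverse $S=I_W+\nabla\psi$. Both maps are monotone along $H$. We have $\varphi(x)+\psi(y)+\frac12|x-y|^2\ge0$, with equality for $y=Tx$, and
\begin{equation}\label{MAj}
\log\det g=\la\xi,x\ra+\tfrac12|\xi|^2+f_1(T)-f_0\,.
\end{equation}

\subsection{The transport diffusion}

On $F$ consider the operator
$$
\A v=\tr(g^{-1}\nabla^2v)-\la\nabla V(T),\nabla v\ra .
$$
It is the Laplacian of the complete metric $g$ with the weight $\pi\rho_j$, and its square field is $\Gamma(v,w)=\la g^{-1}\nabla v,\nabla w\ra$. We write $\Gamma(v)=\Gamma(v,v)$ and $\Gamma_2(v)=\frac12\A\Gamma(v)-\Gamma(v,\A v)$. For vector valued functions we sum over the components. The definition of $\A$ and the derivative of (\ref{MAj}) give
\begin{equation}\label{Ax}
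\A x=-T-\nabla f_1(T),\quad \A T=-x-\nabla f_0,\quad \A\xi=\xi+\nabla f_1(T)-\nabla f_0 .
\end{equation}
Put $\|M\|_g=\|g^{-1/2}Mg^{-1/2}\|_2$ and $Q=\nabla^3\Phi(g^{-1}\nabla v,\cdot,\cdot)$. Kolesnikov's formula (\cite{Kol}, \cite[Section 3]{KK}) reads
\begin{align*}
\Gamma_2(v)={}&\|\nabla^2v-\tfrac12Q\|_g^2+\tfrac14\|Q\|_g^2\\
&+\tfrac12\nabla^2U(g^{-1}\nabla v,g^{-1}\nabla v)+\tfrac12\nabla^2V(T)(\nabla v,\nabla v),
\end{align*}
where $\nabla^2v-\frac12Q$ is the Riemannian Hessian of $v$. Since $U$ and $V$ are convex,
\begin{equation}\label{G2}
\Gamma_2(v)\ge\tfrac12\|\nabla^2v\|_g^2,\qquad\Gamma(\Gamma(v))\le4\Gamma(v)\Gamma_2(v).
\end{equation}
Consequently the semigroup $P_t=e^{t\A}$ satisfies the local Poincar\'e inequality and its reverse \cite[Section 4.7]{BGL}:
\begin{equation}\label{poinc}
2t\,\Gamma(P_tv)\le P_t|v|^2-|P_tv|^2\le2t\,P_t\Gamma(v).
\end{equation}

Let $g$ act as the identity on $\ker\pi$. For $x\in W$, let $X$ be the solution of the first equation below with $X_0=x$. Then $Y=T(X)$ solves the second one:
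\begin{equation}\label{sde}
\begin{aligned}
dX&=-(Y+\nabla f_1(Y))\,dt+\sqrt2\,g^{-1/2}(X)\,dB,\\
dY&=-(X+\nabla f_0(X))\,dt+\sqrt2\,g^{1/2}(X)\,dB.
\end{aligned}
\end{equation}
The process $\pi X$ has generator $\A$, and $X-\pi X$ is an Ornstein-Uhlenbeck process. For fixed $j$ all moments are finite, so the local martingales below are martingales. Also, $E|\pi X_t|^2$ grows at most linearly, because
$$
\A\la x,T\ra=2\dim F-\la\nabla U,x\ra-\la\nabla V(T),T\ra
$$
is bounded above on $F$. Note that (\ref{sde}) is symmetric in the two measures. Hence each statement below has a mirror image, in which $(\Om_0,f_0,T,X)$ and $(\Om_1,f_1,S,Y)$ are exchanged.

\section{Estimates of the first derivative}\label{s-first}

The following estimates are the point where the dimension is eliminated.

\begin{proposition}\label{first}
For each $x_0\in\Om_0$ there are a ball around $x_0$, a constant $C$ and a function $\eps(t)$ tending to zero with $t$, such that for all $j$ and all starting points $x$ in this ball:
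\begin{enumerate}
\item[(a)] $\|\xi(x)\|_*\le C$;
\item[(b)] $E\int_0^2\big(\|X_t\|^2+\|Y_t\|^2+\|\nabla f_0(X_t)\|_*+\|\nabla f_1(Y_t)\|_*\big)dt\le C$;
\item[(c)] $E\int_0^t\|\nabla f_0(X_s)\|_*\,ds\le\eps(t)$;
\item[(d)] if $x$ is restricted to a compact set and $\eta>0$, there is a compact set $K\subset W$, independent of $j$ and $x$, which contains $X_t$ and $Y_t$ for all $t\le1$ with probability at least $1-\eta$.
\end{enumerate}
\end{proposition}

These assertions concern only the law of $X$, so we may choose the probability space. We take the one given by the next lemma.

\begin{lemma}\label{control}
For $r>0$ there are, on some filtered probability space, a $W$-valued Brownian motion $B$ and an adapted $H$-valued process $u$ with $E\int_0^t|u|^2ds\le C(1+t)$, such that the solution of
$$
dR=(u-R)\,dt+\sqrt2\,dB,\qquad R_0=0,
$$
satisfies $\|R_t\|\le r$ for all $t$.
\end{lemma}

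\begin{proof}
For a Brownian motion $b$ the event $\sup_{t\le1}\|b_t\|\le r/8$ has probability $p_0>0$. Condition the increments of $b$ on each interval $[m,m+1]$, independently, on this event. Up to time $m$ the new law has relative entropy $m\log(1/p_0)$. By the theorem of Girsanov and F\"ollmer \cite{Fol}, which rests on predictable representation and holds in any dimension, $b$ is now the sum of a Brownian motion $B$ and an adapted $H$-valued drift whose mean energy is twice the entropy. Thus $\sqrt2\,db=\sqrt2\,dB+u\,dt$ with $E\int_0^m|u|^2dt=4m\log(1/p_0)$. Integrating $R_t=\sqrt2\int_0^te^{s-t}db_s$ by parts on each unit interval gives $\|R_t\|\le\sqrt2\,\frac r4(1+\sum_{i\ge0}e^{-i})\le r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{first}]
Choose $a_1\in\Om_1\cap H$, $r>0$ and $M$ such that $f_0\le M$ on $B(x_0,5r)$ and $f_1\le M$ on $B(a_1,4r)$, for all $j$. Then choose $a_0\in H$ with $\|a_0-x_0\|\le r/2$. For $x\in B(a_0,2r)$ put
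$$
O_t=e^{-t}(x-a_0)+R_t,\qquad\alpha=X-O-a_0,\qquad\beta=Y-O-a_1 .
$$
We have $\|O\|\le3r$, $\alpha_0=0$ and $\beta-\alpha=\xi(X)+a_0-a_1$. The processes $\alpha$ and $\beta$ take their values in $H$, and
\begin{equation}\label{ab}
\begin{aligned}
d\alpha&=-(\beta+a_1+u+\nabla f_1(Y))\,dt+\sqrt2\,(g^{-1/2}-I)\,dB,\\
d\beta&=-(\alpha+a_0+u+\nabla f_0(X))\,dt+\sqrt2\,(g^{1/2}-I)\,dB.
\end{aligned}
\end{equation}
Since $f_i\le M$ on $B(O+a_i,r)$, convexity gives
\begin{equation}\label{conv}
\begin{aligned}
\la\nabla f_0(X),\alpha\ra&\ge r\|\nabla f_0(X)\|_*+f_0(X)-M,\\
\la\nabla f_1(Y),\beta\ra&\ge r\|\nabla f_1(Y)\|_*+f_1(Y)-M.
\end{aligned}
\end{equation}
Moreover $f_0(X)\ge-C(1+|\alpha|)$ and $f_1(Y)\ge-C(1+|\beta|)$. The It\^o correction of $\la\alpha,\beta\ra$ is $2\tr[(g^{-1/2}-I)(g^{1/2}-I)]$, which is nonpositive. Using also $-\la\alpha,\beta\ra\le\frac12(|\alpha|^2+|\beta|^2)$, we find that the drift of $e^{-t}\la\alpha,\beta\ra$ is at most
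$$
e^{-t}\Big(C(1+|u|^2)-\tfrac14|\alpha|^2-\tfrac14|\beta|^2-r\|\nabla f_0(X)\|_*-r\|\nabla f_1(Y)\|_*\Big).
$$
The initial value is zero, and $-e^{-t}E\la\alpha_t,\beta_t\ra\le\frac14e^{-t}E|\beta_t-\alpha_t|^2\to0$ as $t\to\infty$. Therefore
$$
E\int_0^\infty e^{-t}\big(|\alpha|^2+|\beta|^2+\|\nabla f_0(X)\|_*+\|\nabla f_1(Y)\|_*\big)dt\le C.
$$
This proves (b). It also proves (a), because by (\ref{Ax})
$$
\xi(x)=E\int_0^\infty e^{-t}\big(\nabla f_0(X_t)-\nabla f_1(Y_t)\big)dt .
$$

The drifts in (\ref{ab}) have bounded mean variation on $[0,2]$, and $E(|\alpha_t|+|\beta_t|)\le C$ for $t=0$ and for some $t\in[1,2]$. So the martingale parts are bounded in $L^1$, and Doob's inequality gives
$$
P\Big(\sup_{t\le1}(|\alpha_t|+|\beta_t|)>\lambda\Big)\le C/\lambda .
$$
The balls of $H$ are compact in $W$, and $R$ is a fixed continuous process. This proves (d).

For (c), let $x\in B(a_0,r)$ and $\gamma=Y-O-a_0=\alpha+\xi(X)$. The drift of $\psi(Y)$ is $\tr(I-g)+\la\xi,X+\nabla f_0(X)\ra$, and $d\gamma=d\beta$. Hence $G=\psi(Y)+\frac12|\gamma|^2$ has the drift
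$$
2\tr(I-g^{1/2})+\la\xi,X\ra-\la\nabla f_0(X),\alpha\ra-\la\gamma,\alpha+a_0+u\ra .
$$
Now $2\tr(I-g^{1/2})\le-\log\det g$. By (\ref{MAj}) and (\ref{conv}), this drift is at most
\begin{multline*}
-\tfrac12|\gamma|^2-\tfrac12|\alpha|^2-f_1(Y)+M-r\|\nabla f_0(X)\|_*-\la\gamma,a_0+u\ra\\
\le C(1+|u|^2)-r\|\nabla f_0(X)\|_* .
\end{multline*}
We have $G_0=-\varphi(x)$ and $G_t\ge-\varphi(O_t+a_0)$. The point $O_t+a_0$ stays in $B(a_0,2r)$, where $\varphi$ is $C$-Lipschitz by (a). Thus
$$
r\,E\int_0^t\|\nabla f_0(X)\|_*ds\le C\,E\int_0^t(1+|u|^2)ds+C\,(rt+E\|R_t\|),
$$
which is (c). All four assertions hold on $B(x_0,r/2)$.
\end{proof}

\section{The images of interior points}\label{s-interior}

In this section $j$ tends to infinity along a subsequence, $x_j\to x_0\in\Om_0$, and the $j$-th diffusion starts at $x_j$. Our aim is the following.

\begin{proposition}\label{interior}
Along a further subsequence, $T_jx_j$ converges to a point $y_0\in\Om_1$, and there are times $s_j\to0$ such that, with $x_*=x_0$ and for every $\delta>0$,
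\begin{equation}\label{stay}
\lim_{s\to0}\limsup_{j\to\infty}P\Big(\sup_{s_j\le t\le s}\|X_t-x_*\|+\sup_{0\le t\le s}\|Y_t-y_0\|>\delta\Big)=0 .
\end{equation}
\end{proposition}

If $y_0$ were a boundary point, the drift $-\nabla f_1(Y)$ could make $X$ jump at time zero in the limit. We first show that the curvature inequality forces such a jump to be deterministic.

\begin{lemma}\label{jump}
Along a further subsequence, $T_jx_j\to y_0\in\overline\Om_1$, and (\ref{stay}) holds for some $s_j\to0$ and $x_*=x_0-n$, where $n\in W^*$.
\end{lemma}

\begin{proof}
By Proposition \ref{first}(a) we may assume that $T_jx_j$ converges to some $y_0\in W$. By (b) and Helly's theorem we may assume that the functions $\lambda_j(t)=E\int_0^t\|\nabla f_1(Y)\|_*ds$ converge pointwise on $[0,1]$ to an increasing function $\lambda$. Choose $s_j\to0$ so slowly that $\lambda_j(s_j)\to\lambda(0+)$. We may also assume that $n_j=E\int_0^{s_j}\nabla f_1(Y)ds$ converges weak$^*$ to some $n\in W^*$.

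Let $e\in W^*$, enlarge $F$ so as to contain $e$, and let $v$ be either $\la e,\cdot\ra$ or $\la e,T(\cdot)\ra$. Let $0\le s'\le s<t$. By (\ref{poinc}), the martingale $P_{t-\sigma}v(X_\sigma)$ has at time $s$ a variance of at most
$$
2s\,E[\Gamma(P_{t-s}v)(X_s)]\le\frac{s}{t-s}\,E[v(X_t)^2].
$$
For $\sigma\ge s'$ it differs from $v(X_\sigma)$ by at most $E[\int_{s'}^t|\A v(X)|\,|\,\calF_\sigma]$. Doob's inequalities give
\begin{multline}\label{conc}
P\Big(\sup_{s'\le\sigma\le s}|v(X_\sigma)-Ev(X_t)|>2\delta\Big)\\
\le\frac1\delta E\int_{s'}^t|\A v(X_\sigma)|\,d\sigma+\frac{s\,E[v(X_t)^2]}{(t-s)\delta^2}\,.
\end{multline}

Given $t\le1/2$, choose $t_j\in[t,2t]$ with $E(\|X_{t_j}\|^2+\|Y_{t_j}\|^2)\le C/t$, and use (\ref{conc}) at the time $t_j$. For $v=\la e,\cdot\ra$ take $s'=s_j$. By (\ref{Ax}) and (b), both $E\int_{s_j}^{t_j}|\A v|$ and $|Ev(X_{t_j})-\la e,x_j-n_j\ra|$ are at most
$$
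\|e\|_*\big(C\sqrt t+\lambda_j(2t)-\lambda_j(s_j)\big).
$$
For $v=\la e,T(\cdot)\ra$ take $s'=0$. By (c), both $E\int_0^{t_j}|\A v|$ and $|Ev(X_{t_j})-\la e,T_jx_j\ra|$ are at most $\|e\|_*(C\sqrt t+\eps(2t))$. Let $j\to\infty$, then $s\to0$, then $t\to0$. We obtain (\ref{stay}) with $|\la e,\cdot\ra|$ in place of the norm. The weak and the norm topologies agree on compact sets, so (d) gives (\ref{stay}) itself.

Suppose that $y_0\notin\overline\Om_1$. By (\ref{approx}) and the inequality $f_1(y)-f_1(a_1)\le\la\nabla f_1(y),y-a_1\ra$, the norm $\|\nabla f_1\|_*$ tends to infinity uniformly near $y_0$. Together with (\ref{stay}) this contradicts (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{interior}]
We first show that $n$ is an outer normal:
\begin{equation}\label{normal}
\la n,y_0-y\ra\ge0\quad\text{for all }y\in\overline\Om_1 .
\end{equation}
Take $e\in W^*$ with $y_0-e\in\Om_1$, and let $\delta$ be small. If $y=Tx\in B(y_0,\delta)$, then convexity and (\ref{approx}) give
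\begin{equation}\label{super1}
\A\la e,x\ra=-\la e,y+\nabla f_1(y)\ra\le C+f_1(y-e)-f_1(y)\le C .
\end{equation}
At the same points $\la e,x\ra\ge\la e,S(y-e)\ra\ge-C$, by monotonicity and the mirror image of (a). Let $\tau$ be the exit time of $Y$ from $B(y_0,\delta)$. Then $E\la e,X_{s_j\wedge\tau}\ra\le\la e,x_j\ra+Cs_j$, and $X_{s_j\wedge\tau}\to x_0-n$ in probability. Fatou's lemma yields $\la e,n\ra\ge0$. The points $y_0-e$ are dense in $\Om_1$, so (\ref{normal}) follows.

If $y_0\in\Om_1$, then (\ref{normal}) forces $n=0$ and the proof is complete. Suppose that $y_0\in\partial\Om_1$. If $n\ne0$, put $m=n$. If $n=0$, let $m\in W^*$ be a nonzero outer normal at $y_0$, so small that $x_0+m\in\Om_0$. In both cases $m$ satisfies (\ref{normal}) and $x_*+m\in\Om_0$. Fix $e$ as above. Since $y_0-e$ is an interior point, $\la e,m\ra>0$. Put
$$
w(x)=\la m,y_0-Tx\ra,\qquad v(x)=\la e,x-x_*\ra+\delta\|e\|_* .
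$$
Then $\Gamma(v,w)=-\la g^{-1}e,gm\ra=-\la e,m\ra$, whatever the matrix $g$ is. For small $\delta$ we have on $B(x_*,\delta)$
\begin{equation}\label{super2}
\A w=\la m,x+\nabla f_0(x)\ra\le C+f_0(x+m)-f_0(x)\le C .
\end{equation}
For $0<\eps\le\delta$ consider the open set
$$
\mathcal O=\{x:\ \|x-x_*\|<\delta,\ \|Tx-y_0\|<\delta,\ w(x)>-\eps\}.
$$
On its closure, $v$ and $w+\eps$ lie in $[0,C\delta]$. The constants in (\ref{super1}) and (\ref{super2}) do not increase when $\delta$ decreases. So we can fix $\delta$, with $B(x_*+m,\delta)\subset\Om_0$, such that
$$
\A\big(v\,(w+\eps)\big)\le C\delta-2\la e,m\ra\le-\la e,m\ra\quad\text{on }\mathcal O .
$$
Let $\tau$ be the first time $t\ge s_j$ at which $X_t\notin\mathcal O$. Since $w(X_{s_j})\to0$ in probability, It\^o's formula gives, for every $s>0$,
\begin{equation}\label{exit}
\la e,m\ra\limsup_jE[\tau\wedge s-s_j]\le\limsup_jE\big[\big(1_{\mathcal O}\,v\,(w+\eps)\big)(X_{s_j})\big]\le C\eps .
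\end{equation}

On the other hand, by (\ref{stay}) and (d) there are $s>0$ and a compact set $K$, both independent of $\eps$, with the following property. For large $j$, with probability at least $1/2$, we have $X_t\in K$, $\|X_t-x_*\|<\delta$ and $\|Y_t-y_0\|<\delta$ on the whole interval $[s_j,s]$. By monotonicity,
$$
w(x)\ge\la m,y_0-T_j(x+m)\ra .
$$
Lemma \ref{jump} applies to every sequence in the compact subset $m+(K\cap B(x_*,\delta))$ of $\Om_0$: a subsequence of its images converges to a point of $\overline\Om_1$. As $m$ is an outer normal, it follows that $w>-\eps$ on $K\cap B(x_*,\delta)$ for large $j$. Thus $P(\tau\ge s)\ge1/2$ for large $j$, and (\ref{exit}) gives $\la e,m\ra s/2\le C\eps$. This is false for small $\eps$.
\end{proof}

\section{Estimates of the second derivative}\label{s-second}

We can now obtain bounds on a neighbourhood in $W$.

\begin{proposition}\label{second}
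For each $x_0\in\Om_0$ there is an integer $N$ such that, for $j\ge N$, $x\in B(x_0,1/N)$, $k\in W$ and $h\in H$ with $|h|\le1/N$,
\begin{gather*}
N^{-1}I\le g(x)\le NI,\qquad|\nabla\xi(x)k|\le N\|k\|,\\
\|\nabla\xi(x+h)-\nabla\xi(x)\|_2\le N|h|^{1/N}.
\end{gather*}
\end{proposition}

If this were false, the bounds would fail for each $N$ at some index $j\ge N$ and some point of $B(x_0,1/N)$. It therefore suffices to take a sequence $x_j\to x_0$ as in Section \ref{s-interior}, and to prove the bounds at the points $x_j$, with a fixed $N$, along a subsequence. We take the subsequence given by Proposition \ref{interior}, and $j$ large.

Choose $\delta$ so small that Proposition \ref{first} holds on $B(x_0,8\delta)$, its mirror image holds on $B(y_0,8\delta)$, and $\|\nabla f_0\|_*$, $\|\nabla f_1\|_*$ are bounded on these respective balls. Let $p(x)$ be the distance in $W$ from $x$ to $\ker\pi$. This is a norm on $F$, and $|\la e,x\ra|\le\|e\|_*\,p(x)$ for $e\in F$. We now work in $F$, writing $x_j,X,Y$ for their projections. Put
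$$
\chi(x)=p(x-x_0)+p(Tx-y_0),\qquad D=\{x\in F:\chi(x)<7\delta\}.
$$
If $x\in\overline D$, then $x\in\pi B(x_0,8\delta)$ and $Tx\in\pi B(y_0,8\delta)$. Hence, on $\overline D$,
\begin{equation}\label{onD}
p(x)+p(Tx)+\|\xi\|_*+\|\nabla f_0\|_*+\|\nabla f_1(T)\|_*+\int_0^2P_t(\chi^2)\,dt\le C .
\end{equation}

\begin{lemma}\label{cutoff}
There is a smooth function $q$ on $F$ such that $q(x_j)\le1$, $q\ge6$ on $\partial D$, and $\Gamma(q)+|\A q|\le C$ on $D$.
\end{lemma}

\begin{proof}
Let $J_t=\int_0^t(p(X)+p(Y)+|\nabla f_0(X)|+|\nabla f_1(Y)|)\,ds$. By (b), (c) and the mirror image of (c), there is $t_0\le1$ such that $EJ_{2t_0}\le\delta/4$ for all $j$ and all starting points in $\overline D$. Jensen's inequality and (\ref{sde}) give
\begin{equation}\label{jensen}
\chi(X_\sigma)\le E[\chi(X_t)+J_t\,|\,\calF_\sigma],\qquad\sigma\le t .
\end{equation}
In particular $P_t\chi\ge6\delta$ on $\partial D$ for $t\le t_0$.

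Now start at $x_j$, and choose $t\in[t_0,2t_0]$ with $E[\chi(X_t)^2]\le C/t_0$. For $\sigma\le t_0$, (\ref{jensen}) gives
$$
E\chi(X_\sigma)\le\frac\delta2+\frac\delta4+\Big(\frac C{t_0}\,P\big(\chi(X_\sigma)>\delta/2\big)\Big)^{1/2}.
$$
By (\ref{stay}) there is $s\in(0,t_0]$ such that $P_\sigma\chi(x_j)\le\delta$ for all $\sigma\in[s/2,s]$ and all large $j$. Take a smooth probability density $\vartheta$ supported in $(s/2,s)$, and put $q=\delta^{-1}\int\vartheta(\sigma)P_\sigma\chi\,d\sigma$. Then $\A q=-\delta^{-1}\int\vartheta'(\sigma)P_\sigma\chi\,d\sigma$, and the bounds follow from (\ref{poinc}) and (\ref{onD}).
\end{proof}

For $a\le5$ put $D_a=\{x\in D:q(x)<a\}$. Composing $q$ with a fixed smooth function, we get $\zeta_a\in C_c^\infty(D)$ with values in $[0,1]$, equal to $1$ on $D_a$ and to $0$ where $q\ge a+\frac12$, and such that $\Gamma(\zeta_a)+|\A\zeta_a|\le C$. For any of these functions $\zeta$ and any smooth $w$, (\ref{G2}) gives
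$$
4\zeta\,|\Gamma(\zeta,\Gamma(w))|\le\zeta^2\Gamma_2(w)+16\,\Gamma(\zeta)\Gamma(w),
$$
and therefore
\begin{equation}\label{bochner}
\A\big(\zeta^2\Gamma(w)\big)\ge\zeta^2\Gamma_2(w)+2\zeta^2\Gamma(w,\A w)-C\,1_{{\rm supp}\,\zeta}\,\Gamma(w).
\end{equation}

\begin{lemma}\label{gradient}
On $D_4$ we have $cI\le g\le CI$, $\|\nabla\xi\|_2\le C$, and $|\nabla\xi\,k|\le C\|k\|$ for all $k\in W$.
\end{lemma}

\begin{proof}
Let $w$ be smooth, with values in a Euclidean space, and suppose that $|w|+|\A w|\le1$ on $D$. We claim that $\Gamma(w)\le C$ on $D_4$. Put
$$
w_1=\int_0^\infty e^{-t}P_t\big(\zeta_5(w-\A w)\big)dt,\qquad w_2=w-w_1 .
$$
Then $|w_1|\le1$, and $\Gamma(w_1)^{1/2}\le\int_0^\infty e^{-t}(2t)^{-1/2}dt$ by (\ref{poinc}). On $D_5$ we have $\A w_2=w_2$ and $|w_2|\le2$, so that $\A|w_2|^2\ge2\Gamma(w_2)$. By (\ref{bochner}), the function $\zeta_4^2\Gamma(w_2)+C|w_2|^2$ is $\A$-subharmonic on the bounded set $D_5$. The maximum principle proves the claim.

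By (\ref{Ax}) and (\ref{onD}) the claim applies to $c\,\xi$. If $\lambda_i$ are the eigenvalues of $g=I+\nabla\xi$, then $\Gamma(\xi)=\sum_i(\lambda_i-1)^2/\lambda_i$. This gives the first two bounds. For the third, apply the claim to the scalar function $c\,\la\xi,k\ra/\|k\|$, whose gradient is a multiple of $\nabla\xi\,k$.
\end{proof}

\begin{lemma}\label{holder}
For $|h|\le c$ we have $\|\nabla\xi(x_j+h)-\nabla\xi(x_j)\|_2\le C|h|^{c}$.
\end{lemma}

\begin{proof}
Put $\zeta=\zeta_3$, $\theta=\nabla\xi$ and $\kappa=\Delta f_0+(\Delta f_1)(T)\ge0$. Fix $x\in D_2$ and $t\le1$. Since $\zeta(x)=1$ and $|\A\zeta|\le C$, we have $P_t(1-\zeta)(x)\le Ct$. For the same reason the exit time $\tau$ from $D_4$ satisfies $P(\tau\le t)\le Ct$.

We first show that
\begin{equation}\label{kato}
\int_0^tP_s(\zeta^2\kappa)(x)\,ds\le C\sqrt t .
\end{equation}
Let $v=f_0+f_1(T)-f_0(x)-f_1(Tx)$. On $D_4$, by (\ref{onD}) and Lemma \ref{gradient}, $|v|+\Gamma(v)\le C$ and
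$$
\A v\ge\tr(g^{-1}\nabla^2f_0)+\tr\big(g\,\nabla^2f_1(T)\big)-C\ge c\kappa-C .
$$
Hence $\A(\zeta^2v)\ge c\zeta^2\kappa-C$. Moreover $|v(z)|\le C(p(z-x)+p(Tz-Tx))$ on $D$. Up to time $\tau$, each of $X-x$ and $Y-Tx$ is the sum of $\sqrt2\,\pi B$, a drift whose rate is bounded for $p$, and a martingale whose coefficient $\sqrt2(g^{\mp1/2}-I)$ is bounded in Hilbert-Schmidt norm. Since $E\|B_t\|=C\sqrt t$, we get $P_t(\zeta^2v)(x)\le C\sqrt t$, and (\ref{kato}) follows.

Let $\ell$ be a constant matrix with $\|\ell\|_2\le\sup_{D_4}\|\theta\|_2$, and let $w(z)=\xi(z)-\ell z$. By (\ref{Ax}),
$$
\nabla\A w=\theta+\ell g+(I+\ell)\nabla^2f_1(T)\,g-\nabla^2f_0 .
$$
As $f_0$ and $f_1$ are convex, the Hilbert-Schmidt norm of this matrix is at most $C(1+\kappa)$ on $D_4$. By (\ref{G2}) we also have $\Gamma_2(w)\ge c\|\nabla\theta\|_2^2$ there. Put
$$
\omega(t)=\int_0^tP_s\big(\zeta^2\|\nabla\theta\|_2^2\big)(x)\,ds .
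$$
Integrating (\ref{bochner}) and using (\ref{kato}), we obtain
\begin{equation}\label{cacc}
\omega(t)+\|\theta(x)-\ell\|_2^2\le C\,P_t\big(\zeta^2\|\theta-\ell\|_2^2\big)(x)+C\sqrt t .
\end{equation}
The choice $\ell=0$ gives $\omega(1)\le C$. Next choose $\ell=P_t(\zeta\theta)(x)$. By (\ref{poinc}), at the point $x$,
$$
P_t\big(\zeta^2\|\theta-\ell\|_2^2\big)\le2P_t\|\zeta\theta-\ell\|_2^2+Ct\le4tP_t\Gamma(\zeta\theta)+Ct\le Ct\,\omega'(t)+Ct .
$$
So there is a constant $K\ge4$ such that
\begin{equation}\label{hole}
\omega(t)+\|\theta(x)-P_t(\zeta\theta)(x)\|_2^2\le K\big(t\,\omega'(t)+\sqrt t\big).
\end{equation}
The function $\tilde\omega=\omega+4\sqrt t$ then satisfies $\tilde\omega\le Kt\,\tilde\omega'$, whence $\omega(t)\le Ct^{1/K}$. Averaging (\ref{hole}) gives
$$
\frac1s\int_s^{2s}\|\theta(x)-P_t(\zeta\theta)(x)\|_2^2\,dt\le Cs^{1/K},\qquad x\in D_2,\ s\le\tfrac12 .
$$
On $D_4$ we have $|\nabla q|\le C$, so $D_2$ contains a Euclidean ball of radius $c$ around $x_j$. By (\ref{poinc}), $P_t(\zeta\theta)$ is $Ct^{-1/2}$-Lipschitz on this ball. Consequently
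$$
\|\theta(x_j+h)-\theta(x_j)\|_2\le Cs^{1/(2K)}+C|h|\,s^{-1/2},
$$
and we take $s=|h|$.
\end{proof}

Lemmas \ref{gradient} and \ref{holder} give the required bounds at $x_j$. This completes the proof of Proposition \ref{second}.

\section{Classical solutions of the Monge-Amp\`ere equation}\label{s-main}

We restore the index $j$. The symbols without it now refer to $\rho$ and $\nu$.

\begin{theorem}\label{main}
Let $L_i=e^{-f_i}1_{\Om_i}$, $i=0,1$, be admissible densities. There is a locally Lipschitz, everywhere G\^ateaux differentiable function $\varphi:\Om_0\to\R$ with the following properties.
\begin{enumerate}
\item The map $T=I_W+\nabla\varphi$ is a homeomorphism of $\Om_0$ onto $\Om_1$. It is the unique continuous version of the optimal map from $L_0\cdot\mu$ to $L_1\cdot\mu$. The map $\nabla\varphi:\Om_0\to H$ is locally Lipschitz for the norm of $W$.
\item At every $x\in\Om_0$, $\nabla\varphi$ has a G\^ateaux derivative $\nabla^2\varphi(x):W\to H$, and $(x,k)\mapsto\nabla^2\varphi(x)k$ is continuous on $\Om_0\times W$. As a Hilbert-Schmidt operator on $H$, $\nabla^2\varphi$ is continuous on $\Om_0$ and locally H\"older continuous along $H$. The operator $I_H+\nabla^2\varphi(x)$ is positive and invertible.
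\item The function $\calL\varphi$ exists everywhere in $\Om_0$ and is continuous, and the Monge-Amp\`ere equation (\ref{MA}) holds at every point of $\Om_0$.
\end{enumerate}
The same statements hold for $T^{-1}$, with the two measures exchanged.
\end{theorem}

\begin{proof}
Normalize $\varphi_j$ to vanish at a fixed point of $\Om_0$. By Propositions \ref{first} and \ref{second}, the maps $\varphi_j:\Om_0\to\R$ and $\xi_j:\Om_0\to H$ are locally equi-Lipschitz. The sequence $\xi_j(x)$ is bounded in $W^*$, hence relatively compact in $H$. By Ascoli's theorem, along a subsequence, $\varphi_j\to\varphi$ and $\xi_j\to\xi$ uniformly on compact subsets of $\Om_0$. Likewise $S_j\to S$ on $\Om_1$. Put $T=I_W+\xi$. By Proposition \ref{interior} and its mirror image, $T(\Om_0)\subset\Om_1$ and $S(\Om_1)\subset\Om_0$. Equicontinuity allows us to pass to the limit in $S_j\circ T_j=T_j\circ S_j=I_W$. So $T$ is a homeomorphism onto $\Om_1$, with inverse $S$.

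By (\ref{approx}) and dominated convergence, $T\rho=\nu$. The measure $\rho_j$ is the image of $\mu$ under a bijection which contracts along $H$ \cite{Caf2}, so it inherits Talagrand's inequality. Since $f_0^j\le f_0+c_j$, we get $d_H^2(\rho,\rho_j)\le2c_j\to0$, and similarly $d_H(\nu,\nu_j)\to0$. Fatou's lemma now gives
$$
\int|\xi|^2d\rho\le\lim_jd_H^2(\rho_j,\nu_j)=d_H^2(\rho,\nu)<\infty .
$$
Thus $T$ is the optimal map. A continuous version is unique because $\rho$ charges every nonempty open subset of $\Om_0$.

Let $x_j\to x\in\Om_0$ and $h\in H$. For small $t>0$ and large $j$, Proposition \ref{second} gives
$$
\Big|\nabla\xi_j(x_j)h-\frac{\xi_j(x_j+th)-\xi_j(x_j)}t\Big|\le Nt^{1/N}|h|^{1+1/N}.
$$
Hence $\nabla\xi_j(x_j)h$ converges in $H$ to a limit $\theta(x)h$, which does not depend on the sequence $(x_j)$. The bound $|\nabla\xi_j\,k|\le N\|k\|$ extends this convergence to all $k\in W$. For a bounded operator $M:W\to H$ we have $\|M\|_2^2=\int|Mk|^2d\mu(k)$. By dominated convergence, $\nabla\xi_j(x_j)\to\theta(x)$ in Hilbert-Schmidt norm. As this holds for every sequence $x_j\to x$, the map $\theta$ is continuous in that norm. It inherits the bounds of Proposition \ref{second}, so $(x,k)\mapsto\theta(x)k$ is continuous too. For small $k\in W$ we obtain in the limit
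$$
\varphi(x+k)-\varphi(x)=\int_0^1\la\xi(x+tk),k\ra\,dt,\quad\xi(x+k)-\xi(x)=\int_0^1\theta(x+tk)k\,dt .
$$
Here $\xi$ is weak$^*$ continuous, being continuous in $H$ and locally bounded in $W^*$. Therefore $\xi=\nabla\varphi$ and $\theta=\nabla^2\varphi$, which proves the first two assertions.

Finally, (\ref{MAj}) can be written as
$$
\calL\varphi_j=\log\dett(I_H+\nabla\xi_j)-\tfrac12|\xi_j|^2-f_1^j(T_j)+f_0^j .
$$
The determinant $\dett$ is continuous for the Hilbert-Schmidt norm. So the right hand side converges at each point of $\Om_0$ to the continuous function
$$
\Lambda=\log\dett(I_H+\nabla^2\varphi)-\tfrac12|\nabla\varphi|^2-f_1(T)+f_0 .
$$
It is also bounded, uniformly for large $j$, on a small ball around any $x\in\Om_0$. Indeed Proposition \ref{second} holds there, and $T_j$ sends this ball into a small ball around $Tx\in\Om_1$. Passing to the limit in Dynkin's formula gives, with the notation of (\ref{Ldef}),
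$$
\varphi(x)-E[\varphi(Z_{t\wedge\tau})]=E\int_0^{t\wedge\tau}\Lambda(Z_s)\,ds .
$$
Hence $\calL\varphi(x)=\Lambda(x)$, and this is (\ref{MA}).
\end{proof}

The same limit gives $\int G\,\calL\varphi\,d\mu=\int\la\nabla G,\nabla\varphi\ra\,d\mu$ for Lipschitz functions $G$ supported in a small ball of $\Om_0$. Thus $\calL\varphi$ is also the local divergence of $\nabla\varphi$ in the sense of the Malliavin calculus.

Since $T$ is defined everywhere, it acts on measures which are singular with respect to $\mu$. For $k\in W$ let $\mu_k$ be the translate of $\mu$ by $k$. These measures are mutually singular for distinct classes of $k$ modulo $H$.

\begin{corollary}
For every $k\in W$,
$$
T\big(e^{\la\nabla\varphi,k\ra}L_0\cdot\mu_k\big)=L_1\cdot\mu_k .
$$
\end{corollary}

\begin{proof}
For $T_j$ this is the transport identity on $F$, multiplied by $\exp(\la\pi k,y\ra-\frac12|\pi k|^2)$. Test it on bounded, nonnegative, continuous functions. Fatou's lemma on the left and dominated convergence on the right give the inequality $\le$ between the two measures. The same inequality for $T^{-1}=I_W-\nabla\varphi\circ T^{-1}$ gives the reverse one.
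\end{proof}

\subsection{A convex set without interior}

Suppose that $W$ is infinite dimensional. We show that the theorem does not extend to all log-concave densities, even if continuity is asked only along $H$. Let $(e_i)\subset W^*$ be an orthonormal basis of $H$, and put $x_i=\la e_i,x\ra$. For $i\ge3$ define $r_i$ by $\mu(|x_i|>r_i)=\eps_i=1/(i\log^2i)$, so that $r_i\sim\sqrt{2\log i}$. The closed convex set
$$
A=\{x:|x_i|\le r_i\text{ for all }i\ge3\}
$$
has positive measure. The optimal map $I_W+\xi$ from $\mu$ to $\mu(\cdot|A)$ acts on the $i$-th coordinate by an increasing map $t_i$ onto $(-r_i,r_i)$, with
$$
t_i'(s)=(1-\eps_i)\,e^{(t_i(s)^2-s^2)/2}.
$$
For $\delta>0$ and large $i$ we have $\mu(|x_i|>r_i-\delta)\ge\eps_ie^{\delta r_i-\delta^2/2}$, which is not summable. So almost surely $|x_i|>r_i-\delta$ for infinitely many $i$. For these $i$, with the appropriate sign, $t_i'(x_i\pm2\delta)\le e^{-\delta r_i}$. Thus $\la\nabla\xi(x\pm2\delta e_i)e_i,e_i\ra\to-1$ along a subsequence, whereas the diagonal entries of a Hilbert-Schmidt operator tend to zero. Any version of $\xi$ agrees with this one almost everywhere on almost every coordinate line. Hence, for any version and almost every $x$, the map $h\mapsto\xi(x+h)$ has no continuous Hilbert-Schmidt derivative near $h=0$.

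\section{Log-concave measures in finite dimension}\label{s-finite}

In $\R^d$ the Gaussian factor can be removed, since it served only to prove Proposition \ref{first}.

\begin{theorem}
Let $\rho$ and $\nu$ be absolutely continuous log-concave probability measures on $\R^d$, and let $\Om_0,\Om_1$ be the interiors of their supports. Then the Brenier map $\nabla\Phi$ is a $C^1$ diffeomorphism of $\Om_0$ onto $\Om_1$, and $\nabla^2\Phi$ is positive definite and locally H\"older continuous in $\Om_0$.
\end{theorem}

\begin{proof}
Take $W=H=F=\R^d$, and write the Lebesgue densities as $e^{-f_i}1_{\Om_i}$. Approximate $f_i$ as in Section \ref{s-approx}. Since $f_i\ge c\max_m|x_m|-C$, we may begin the list with the corresponding $2d$ affine functions. Then $f_i^j\ge c|x|-C$ for large $j$. Put $U=f_0^j+|x|^2/(2j)$ and $V=f_1^j+|x|^2/(2j)$, with the constants $c_j$ chosen so that $\rho_j=e^{-U}dx$ and $\nu_j=e^{-V}dx$ are probabilities. Then (\ref{approx}) holds, and each moment of $\rho_j$ and $\nu_j$ is bounded in $j$.

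The inequalities (\ref{G2}) and (\ref{poinc}) are unchanged. In (\ref{Ax}) and (\ref{sde}) the linear drift terms acquire the factor $1/j$. In Sections \ref{s-interior} and \ref{s-second} these terms were only estimated in absolute value. So both sections remain valid once Proposition \ref{first} is established, with constants which may now depend on $d$. We omit $j$ again. Let $B(x_0,3r)\subset\Om_0$, $B(a_1,r)\subset\Om_1$ and $x\in B(x_0,r)$.

If $Tx\neq0$, monotonicity gives $|T|\ge|Tx|/3$ on the ball of radius $r/2$ centered at $x+r\,Tx/|Tx|$. This ball has $\rho_j$-measure at least $c$, and $\int|T|\,d\rho_j\le C$. This proves (a), and in the same way $|Sa_1|\le C$.

Consider the nonnegative functions
$$
G_0(z)=\Phi(x)+\Phi^*(Tz)-\la x,Tz\ra,\qquad G_1(z)=\Phi(z)+\Phi^*(a_1)-\la z,a_1\ra .
$$
We have $G_0(x)=0$ and $G_1(x)\le\la x-Sa_1,Tx-a_1\ra\le C$. As in (\ref{conv}),
\begin{align*}
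\A G_0&=d-\la\nabla U,z-x\ra\le C-r|\nabla U|,\\
\A G_1&=d-\la\nabla V(T),T-a_1\ra\le C-r|\nabla V(T)| .
\end{align*}
Therefore $E\int_0^t|\nabla U(X)|\,ds\le Ct$ and $E\int_0^2|\nabla V(Y)|\,ds\le C$.

For the second moments we use Wang's Harnack inequality (\cite{Wang}, \cite[Section 5.6]{BGL}). Under nonnegative curvature, for $G\ge0$ and $p>1$,
$$
(P_tG(x))^p\le P_t(G^p)(z)\,\exp\frac{p\,{\rm dist}_g(x,z)^2}{4(p-1)t}\,.
$$
Let $x\in B(x_0,r/2)$, $t\le2$ and $|z-x|\le rt/4$. Integration along the segment gives ${\rm dist}_g(x,z)^2\le\la z-x,Tz-Tx\ra\le Ct$. Take $G(z)=|z|^2+|Tz|^2$ and $p=2d$, and integrate over these $z$ with respect to the invariant measure $\rho_j$. We obtain $P_tG(x)\le Ct^{-1/2}$. With the preceding bounds this proves (b) and (c). Assertion (d) follows from (b) by Doob's inequality, as before.

The limit is now taken as in Theorem \ref{main}. It is a diffeomorphism of $\Om_0$ onto $\Om_1$ with the stated regularity, it is the gradient of a convex function, and it sends $\rho$ to $\nu$. By uniqueness \cite{Bre} it is the Brenier map.
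\end{proof}

\end{document}
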